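\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\TV}{\mathrm{TV}}
\numberwithin{equation}{section}

\title{Invariant monotone couplings of determinantal point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K\le K'$ be positive contractions on $\ell^2(W)$, where $W$ is countable. We prove that the corresponding determinantal measures have a monotone coupling that is invariant under all common symmetries of $K$ and $K'$. No soficity, unimodularity or transitivity is assumed. In particular, on every connected locally finite graph, the wired and the free uniform spanning forests have a monotone coupling invariant under all automorphisms. This answers a question that goes back to Benjamini, Lyons, Peres and Schramm, and was solved in the sofic case by Lyons and Thom. A sharp bound for the $\bar d$-distance between determinantal measures and a version for continuous phase spaces follow. The proof rests on a continuity property of conditional kernels obtained from multiplicative functionals.
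\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

\subsubsection{Countable phase spaces}

Let $W$ be a countable set, and let $(e_x)_{x\in W}$ be the standard basis of $\ell^2(W)$. A Hermitian operator $K$ on $\ell^2(W)$ with $0\le K\le 1$ defines a determinantal measure $\PP_K$ on the subsets of $W$, see \S\ref{sec-prelim}. A coupling $(X,X')$ of two such measures is \emph{monotone} if $X\subset X'$ almost surely.

\begin{defn}\label{def-sym}
A \emph{monomial unitary over} a bijection $\gamma:W\to W$ is an operator $u$ with $ue_x=\alpha_xe_{\gamma x}$ and $|\alpha_x|=1$ for all $x$. We call $\gamma$ a \emph{symmetry} of the pair $(K,K')$ if some monomial unitary over $\gamma$ commutes with both $K$ and $K'$.
\end{defn}

If $K\le K'$, then $\PP_K$ and $\PP_{K'}$ have a monotone coupling (Lyons \cite{L03}, Borcea, Br\"and\'en and Liggett \cite{BBL}). A symmetry preserves each of the two measures. Our main result is that the coupling can be made to respect all symmetries as well.

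\begin{thm}[Invariant monotone coupling]\label{thm-A}
If $0\le K\le K'\le 1$, then $\PP_K$ and $\PP_{K'}$ have a monotone coupling that is invariant under every symmetry of $(K,K')$.
\end{thm}

\begin{rem}
For an amenable group of symmetries, it is enough to average an arbitrary monotone coupling. In general this is impossible: Mester \cite{Mester} found two invariant measures on a Cayley graph that have a monotone coupling but no invariant one. Lyons and Thom \cite{LT} proved Theorem \ref{thm-A} for equivariant kernels on Cayley graphs of sofic groups, and an analogue for sofic unimodular random graphs. They approximate the graph by finite ones, and the case of general groups was left open, see also \cite{L14}. To our knowledge, theirs is the most general earlier result.
\end{rem}

Theorem \ref{thm-A} implies a statement about arbitrary pairs. For a Hermitian operator $D$, write $D=D_+-D_-$ for its decomposition into positive and negative parts, and set $|D|=D_++D_-$.

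\begin{thm}[Kernels that are not ordered]\label{thm-B}
Let $0\le K,K'\le 1$ and $D=K'-K$. There is a coupling $\pi$ of $\PP_K$ and $\PP_{K'}$, invariant under every symmetry of $(K,K')$, such that for all $x\in W$,
\begin{equation}\label{two-sided}
\pi(x\in X'\setminus X)\le D_+(x,x),\qquad \pi(x\in X\setminus X')\le D_-(x,x).
\end{equation}
\end{thm}

Let $W$ be the vertex set or the edge set of a connected locally finite graph. Let $\Gamma$ be a group of automorphisms with finitely many orbits in $W$, and let $W_0$ contain one point of each orbit. For $\Gamma$-invariant measures $\PP,\PP'$, Ornstein's distance is
\[
\bar d(\PP,\PP')=\min_\pi\sum_{x\in W_0}\pi(x\in X\triangle X'),
\]
where $\pi$ runs over the $\Gamma$-invariant couplings. A measure is \emph{finitely dependent} if, for some $r$, its restrictions to any two sets at distance more than $r$ are independent.

\begin{cor}\label{cor-dbar}
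If $\Gamma$ consists of symmetries of $(K,K')$, then
\begin{equation}\label{dbar}
\bar d(\PP_K,\PP_{K'})\le\sum_{x\in W_0}|K'-K|(x,x),
\end{equation}
with equality when $K\le K'$. Moreover, $\PP_K$ is a $\bar d$-limit of $\Gamma$-invariant finitely dependent determinantal measures.
\end{cor}

For sofic groups, the continuity of $K\mapsto\PP_K$ in $\bar d$ and the last assertion are due to Lyons and Thom \cite{LT}.

\subsubsection{Continuous phase spaces}

Let $E$ be a metric space whose closed balls are compact, and let $\mu$ be a Radon measure on $E$. Let $K,K'$ be locally trace class positive contractions on $L^2(E,\mu)$. Here a \emph{symmetry} of $(K,K')$ is a $\mu$-preserving bijective isometry $\gamma$ for which some operator $uf=\alpha\cdot(f\circ\gamma^{-1})$, with $\alpha$ Borel and $|\alpha|=1$, commutes with $K$ and $K'$.

\begin{thm}\label{thm-cont}
If $K\le K'$, then the determinantal point processes $\PP_K$ and $\PP_{K'}$ on $E$ have a monotone coupling that is invariant under every symmetry of $(K,K')$.
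\end{thm}

Without the invariance, this is a theorem of Goldman \cite{Goldman}, see also \cite{L14}.

\begin{exam}[Palm subspaces of the Bergman space]
Let $\Gamma$ be a group of M\"obius transformations of the disc $\D$, and let $Z\subset\D$ be a $\Gamma$-invariant set. Consider the Bergman space of $\D$ and its subspace of functions vanishing on $Z$. For finite $Z$ these are the Palm subspaces of \cite{BQ}. Both spaces are preserved by the unitary maps $f\mapsto(f\circ\varphi)\varphi'$, $\varphi\in\Gamma$. After multiplying all functions by $1-|z|^2$, we are in the setting of Theorem \ref{thm-cont}, with the hyperbolic metric and area. So the process of the subspace can be realized inside the Bergman process in a $\Gamma$-invariant way.
\end{exam}

\subsection{Uniform spanning forests}

A \emph{network} is a connected locally finite graph with positive conductances on its edges. It carries the wired and the free uniform spanning forests, $\mathsf{WSF}$ and $\mathsf{FSF}$. We refer to \cite{BLPS,LP} for these, and to \cite{AL} for unimodular random networks.

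\begin{cor}\label{cor-forest}
\begin{itemize}
\item[1)] On every network, $\mathsf{WSF}$ and $\mathsf{FSF}$ have a monotone coupling that is invariant under all automorphisms.
\item[2)] On every unimodular random network, they have a monotone coupling such that the network marked by the two forests is unimodular.
\end{itemize}
\end{cor}

\begin{proof}
Orient the edges arbitrarily, and let $W$ be the edge set. By \cite[Theorem 7.8]{BLPS}, $\mathsf{WSF}=\PP_K$ and $\mathsf{FSF}=\PP_{K'}$. Here $K$ is the projection onto the closed span of the stars, and $K'\ge K$ is the projection onto the orthogonal complement of the finite cycles. An automorphism acts on $\ell^2(W)$ by a signed permutation that preserves both subspaces. So 1) follows from Theorem \ref{thm-A}.

For 2), we may assume that the network $G$ is infinite. Enumerate and orient its edges measurably, and apply Theorem \ref{thm-C} below to the law of $(K,K')$. Two choices of enumeration and orientation differ by a monomial unitary. Hence we get a measurable family of monotone couplings $\pi_G$ that does not depend on the root and commutes with isomorphisms. Integrating a mass transport for the marked network against $\pi_G$ gives a mass transport for $G$, and the mass transport principle follows.
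\end{proof}

\begin{rem}
The question answered by 1) goes back to \cite{BLPS}, see also \cite[Chapter 10]{LP}. Bowen \cite{Bowen} treated Cayley graphs of residually amenable groups, and Lyons and Thom \cite{LT} the sofic case. Statement 1) also covers nonunimodular graphs. Statement 2) is strictly more general than its sofic version, since the Aldous--Lyons conjecture is false \cite{BCLV,BCV}.
\end{rem}

\begin{rem}
Our couplings arise as limits. We do not give a formula for them, and we do not prove that they are factors of i.i.d.\ random variables.
\end{rem}

\subsection{From multiplicative functionals to couplings}

\subsubsection{Conditional kernels}

One step of our proof resembles the method of Bufetov and Qiu \cite{BQ} for comparing Palm measures. A determinantal measure reweighted by a multiplicative functional is again determinantal, with an explicit kernel \cite{Buf}. When the functional diverges, one truncates it, normalizes it, and passes to the limit using a continuity property. In \cite{BQ} this describes the effect of a local change of the configuration, and gives a substitute for the Gibbs property.

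We use a similar limiting argument to describe the effect of a local change of the \emph{kernel}. Conditioning on the configuration $\xi$ in a set $A$ is reweighting by a degenerate multiplicative functional. Its kernel $K^{A,\xi}$ reduces to the Palm kernel when $A=\xi$ is one point. If the spectrum of $K$ stays away from $0$ and $1$, the regularization in Schatten classes of \cite{BQ} is not needed, and two facts hold:
\begin{itemize}
\item $K^{A,\xi}$ depends continuously on $(K,A,\xi)$;
\item if $D$ is supported outside $A$, then $(K+D)^{A,\xi}=K^{A,\xi}+D$.
\end{itemize}
Thus a positive perturbation supported in a finite block can be realized by adding points in that block only.

\subsubsection{Many blocks at once}

We approximate $K'-K$ by a sum of such perturbations. There is no invariant way to perform them one after another. Instead, we give them $m$ random colours and perform all perturbations of one colour together. Blocks of one colour are far apart. By continuity, they are almost independent given the rest of the configuration. A coupling along a random order makes them exactly independent, at a cost $o(1)$ per block as $m\to\infty$.

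A given site belongs to a bounded number of blocks, whatever $m$ is. Its total error is therefore $o(1)$. The estimate is made site by site and never compares the boundary of a set with its volume. This is why no assumption on the group is needed.

\subsection{Organization of the paper}

Notation and quoted results are collected in \S\ref{sec-prelim}. In \S\ref{sec-cov} we state Theorem \ref{thm-C}, a measurable form of Theorem \ref{thm-A}. It is applied to countable phase spaces in \S\ref{sec-discrete} and to continuous ones in \S\ref{sec-cont}, and it is proved in \S\ref{sec-proof}. The coupling along a random order has nothing to do with determinants and is given in the Appendix.

\section{Determinantal measures and couplings}\label{sec-prelim}

\subsection{Configurations and kernels}

Let $\Conf(W)$ be the space of subsets of $W$ with the product topology. It is compact. We write $1_A$ for the projection onto $\ell^2(A)$, and $K_B$ for the compression of $K$ to $\ell^2(B)$. Let $\KK$ be the set of Hermitian operators with $0\le K\le1$, with the Borel structure generated by the matrix entries. For $0<\varepsilon<1/2$, set
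\[
\KK_\varepsilon=\{K\in\KK:\ \varepsilon\le K\le 1-\varepsilon\}.
\]

For $K\in\KK$, the measure $\PP_K$ is characterized by $\PP_K(B\subset X)=\det K_B$ for all finite $B$, see \cite{L03}. Convergence of the entries of $K$ implies weak convergence of $\PP_K$. If $u$ is a monomial unitary over $\gamma$, then $\PP_{uKu^*}=\gamma_*\PP_K$.

On a space $(E,\mu)$ as in Theorem \ref{thm-cont}, a configuration is an integer-valued Radon measure, and configurations carry the vague topology. A locally trace class positive contraction $K$ defines a simple point process $\PP_K$, see \cite{Sosh,ST1}.

\subsection{Multiplicative functionals}

Put $\Psi_g(X)=\prod_{x\in X}g(x)$. If $g$ is bounded and $g=1$ outside a bounded set $B$, then
\begin{equation}\label{fredholm}
\E_{\PP_K}\Psi_g=\det\bigl(1+(g-1)1_BK1_B\bigr).
\end{equation}
On a countable set, \eqref{fredholm} holds whenever $K_B$ is of trace class. We also use its homogeneous form, obtained by expanding both sides. If $B\subset W$ is finite and $a,b$ are functions on $B$, viewed as diagonal matrices, then
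\begin{equation}\label{homog}
\E_{\PP_K}\prod_{x\in B}\bigl(a(x)+b(x)1_{\{x\in X\}}\bigr)=\det(a+bK_B).
\end{equation}

\subsection{Domination on a finite set}

\begin{thm}[Lyons; Borcea, Br\"and\'en and Liggett]\label{thm-finite}
Let $S$ be finite, and let $0\le Q\le Q'\le1$ be Hermitian operators on $\ell^2(S)$. Then $\PP_Q$ and $\PP_{Q'}$ have a monotone coupling.
\end{thm}

Stochastic domination is proved in \cite{L03} for commuting operators and in \cite{BBL} in general. The coupling is then given by Strassen's theorem.

The monotone couplings in Theorem \ref{thm-finite} form a nonempty compact convex set of vectors. We call its element of least Euclidean norm the \emph{distinguished} coupling. It is a Borel function of the two measures, and it commutes with bijections of $S$.

\subsection{Gluing}\label{sec-glue}

Let $\pi_{12}$ and $\pi_{23}$ be the laws of pairs $(Y_1,Y_2)$ and $(Y_2,Y_3)$ in standard Borel spaces, with the same law of $Y_2$. There is a unique law of $(Y_1,Y_2,Y_3)$ with these marginals under which $Y_1$ and $Y_3$ are conditionally independent given $Y_2$. We say that it is obtained by \emph{gluing along} $Y_2$.

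By uniqueness, gluing commutes with Borel isomorphisms of the three spaces. In particular, it preserves invariance under any group. The result is a Borel function of $(\pi_{12},\pi_{23})$, because disintegrations can be chosen to depend measurably on the measure \cite[Chapter 1]{Kal}. Finite chains of couplings are glued by iteration.

\section{Covariant couplings}\label{sec-cov}

\subsection{Statement of the theorem}

Let $\OO=\{(K,K')\in\KK^2:K\le K'\}$.

\begin{defn}
Let $\pi$ be a map from a set $\Omega$ of pairs of operators to probability measures on $\Conf(W)^2$. It is \emph{covariant} if, for every monomial unitary $u$ over a bijection $\gamma$, the set $\Omega$ is invariant under conjugation by $u$ and
\[
\pi(uKu^*,uK'u^*)=\gamma_*\pi(K,K').
\]
\end{defn}

\begin{thm}\label{thm-C}
Let $\lambda$ be a Borel probability measure on $\OO$. There are a Borel set $\Omega\subset\OO$ with $\lambda(\Omega)=1$ and a Borel covariant map $\pi$ on $\Omega$ such that $\pi(K,K')$ is a monotone coupling of $\PP_K$ and $\PP_{K'}$ for every $(K,K')\in\Omega$.
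\end{thm}

No invariance is required of $\lambda$.

\subsection{The two ingredients of the proof}

Say that a Hermitian operator has \emph{degree at most $d$} if each of its columns has at most $d$ nonzero entries. The heart of the paper is the following special case.

\begin{prop}\label{prop-main}
Fix $\varepsilon$ and $d$. Consider the pairs $(K,R)$ such that $R$ is Hermitian of degree at most $d$, and $K$ and $K+R^2$ belong to $\KK_\varepsilon$. On this set there are Borel covariant maps $\pi_m$, $m\ge1$, such that $\pi_m(K,R)$ is a coupling of $\PP_K$ and $\PP_{K+R^2}$, and
\[
\lim_{m\to\infty}\pi_m(K,R)(x\in X\setminus X')=0\qquad\text{for every }x\in W.
\]
\end{prop}

The general case is reduced to it by a covariant form of Kaplansky's density theorem.

\begin{lem}\label{lem-approx}
Fix $0<r\le1$. There are integers $d_n$ and Borel maps $T\mapsto R_n(T)$, defined on Hermitian operators of norm at most $r$, with the following properties. The operator $R_n(T)$ is Hermitian, of norm at most $r$ and of degree at most $d_n$. It converges strongly to $T$. For every monomial unitary $u$, we have $R_n(uTu^*)=uR_n(T)u^*$.
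\end{lem}

Both statements are proved in \S\ref{sec-proof}.

\section{The case of a countable phase space}\label{sec-discrete}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Apply Theorem \ref{thm-C} to the Dirac mass at $(K,K')$. If a monomial unitary over $\gamma$ commutes with $K$ and $K'$, covariance gives $\gamma_*\pi(K,K')=\pi(K,K')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-B}]
Assume first that $K,K'\in\KK_\varepsilon$, and take an integer $m\ge1/\varepsilon$. Set
\[
L_j=K+\tfrac jmD,\qquad L_j^+=L_j+\tfrac1mD_+.
\]
For $0\le j<m$, the operator $L_j^+$ is in $\KK$, because $L_j\in\KK_\varepsilon$ and $\|D_+\|\le1$. Also $L_j^+-L_j=D_+/m$ and $L_j^+-L_{j+1}=D_-/m$. A unitary that commutes with $K$ and $K'$ commutes with all these operators. By Theorem \ref{thm-A} and gluing, there is a chain
\[
X_0\subset Y_0\supset X_1\subset Y_1\supset\dots\supset X_m,\qquad X_j\sim\PP_{L_j},\quad Y_j\sim\PP_{L_j^+},
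\]
whose law is invariant under the symmetries of $(K,K')$.

If $x\in X_m\setminus X_0$, then $x\in Y_j\setminus X_j$ for some $j$. Each of these $m$ events has probability $D_+(x,x)/m$. If $x\in X_0\setminus X_m$, then $x\in Y_j\setminus X_{j+1}$ for some $j$, and each of these events has probability $D_-(x,x)/m$. So $(X_0,X_m)$ satisfies \eqref{two-sided}.

In general, apply this to $\varepsilon+(1-2\varepsilon)K$ and $\varepsilon+(1-2\varepsilon)K'$, whose difference is $(1-2\varepsilon)D$. Then take a weak limit point as $\varepsilon\to0$. Invariance and \eqref{two-sided} pass to the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dbar}]
Adding the two inequalities \eqref{two-sided} gives \eqref{dbar}. Every coupling satisfies $\pi(x\in X\triangle X')\ge K'(x,x)-K(x,x)$, which gives equality when $K\le K'$.

Next, let $K_n=R_n(K^{1/2})^2$, using Lemma \ref{lem-approx} with $r=1$. Then $K_n\in\KK$, and $\Gamma$ consists of symmetries of $(K,K_n)$. Each column of $K_n$ is finitely supported and $\Gamma$ has finitely many orbits, so $K_n(x,y)=0$ when $x$ and $y$ are far enough apart. Hence $\PP_{K_n}$ is finitely dependent. Finally, $|K-K_n|(x,x)\le\|(K-K_n)e_x\|\to0$, and \eqref{dbar} applies.
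\end{proof}

\section{The case of a continuous phase space}\label{sec-cont}

We derive Theorem \ref{thm-cont} from Theorem \ref{thm-C}. Passing from numbers of particles in cells to a discrete determinantal measure is Goldman's transference principle \cite{Goldman,L14}. What we add is a choice of cells and bases that respects the symmetries.

\begin{proof}[Proof of Theorem \ref{thm-cont}]
We may replace $E$ by the support of $\mu$. Fix $0<\delta\le1/2$.

\emph{Step 1: cells.} Take a Poisson process on $E\times[0,\infty)$ with intensity $\mu\otimes dt$. Assign each $z\in E$ to the Poisson point with the smallest time among those at distance less than $\delta$ from $z$. A compact set is covered by finitely many open balls of radius $\delta/2$, and each of them receives a Poisson point in finite time. So almost surely we obtain a locally finite partition of $E$ into Borel cells $E_i$ of diameter at most $2\delta$. Its law is invariant under all symmetries.

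\emph{Step 2: bases.} The operator $1_{E_i}K'1_{E_i}$ is of trace class. In each of its eigenspaces with nonzero eigenvalue, choose a Haar-distributed orthonormal basis, all choices being independent. Let $(f_w)_{w\in W_i}$ be the resulting system in $L^2(E_i,\mu)$. If $f\in L^2(E_i,\mu)$ is orthogonal to it, then $\langle K'f,f\rangle=0$, whence $K'f=Kf=0$. Thus $K$ and $K'$ are supported on the closed span of all the $f_w$.

Let $Q\le Q'$ be their matrices in this system. We extend them by zero to a set $W$ consisting of $\bigsqcup_iW_i$ and infinitely many additional sites. Apply \eqref{fredholm} to functions $g$ that are constant on cells and equal to $1$ on all but finitely many of them. The determinants for $K$ and for $Q$ are equal. Hence the vector $(\#(X\cap E_i))_i$ under $\PP_K$ has the same law as $(\#(Y\cap W_i))_i$ under $\PP_Q$. The same holds for $K'$ and $Q'$.

\emph{Step 3: coupling.} Enumerate $W$ measurably, and apply Theorem \ref{thm-C} to the law of $(Q,Q')$. Given the cells and bases, this yields a coupling of the two vectors of counts with $N_i\le N_i'$ for all $i$. By covariance it does not depend on the enumeration. Sample $X$ and $X'$ independently from $\PP_K$ and $\PP_{K'}$ conditioned on these counts. Averaging over cells and bases gives a coupling $\pi_\delta$ of $\PP_K$ and $\PP_{K'}$.

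Let $\gamma$ be a symmetry, with unitary $u$. The data $((\gamma E_i),(uf_w))$ have the same law as $((E_i),(f_w))$, and they produce the same matrices $Q,Q'$. Since $\gamma$ preserves $\PP_K$ and $\PP_{K'}$, it preserves $\pi_\delta$.

\emph{Step 4: the limit.} The marginals of $\pi_\delta$ are fixed, so there is a weak limit point $\pi$ as $\delta\to0$. It is invariant, because symmetries act on configurations by homeomorphisms.

Let $\varphi,\chi\ge0$ be continuous with compact support, with $\chi=1$ on the closed $1$-neighbourhood of the support of $\varphi$. Under $\pi_\delta$, the points of $X$ can be matched to distinct points of $X'$ at distance at most $2\delta$. So for any $\theta>0$ and all small $\delta$, we have $\pi_\delta$-almost surely
\[
\sum_{x\in X}\varphi(x)\le\sum_{x\in X'}\varphi(x)+\theta\sum_{x\in X'}\chi(x).
\]
This condition is closed, so it holds $\pi$-almost surely. Letting $\theta\to0$ and using countably many $\varphi$, we get $X\subset X'$.
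\end{proof}

\section{Proof of Theorem \ref{thm-C}}\label{sec-proof}

The argument has three parts.
\begin{itemize}
\item[(i)] In \S\ref{sec-cond} we compute the conditional measures of $\PP_K$ for $K\in\KK_\varepsilon$ and prove that they are continuous.
\item[(ii)] In \S\ref{sec-colour} we combine this with Theorem \ref{thm-finite} and the Appendix to prove Proposition \ref{prop-main}.
\item[(iii)] In \S\ref{sec-approx} and \S\ref{sec-end} we approximate a general ordered pair and pass to the limit.
\end{itemize}

\subsection{Conditional kernels}\label{sec-cond}

Let $K\in\KK_\varepsilon$ and $\xi\subset A\subset W$. On $\ell^2(A)$ we have
\[
K_A-1_{A\setminus\xi}=\bigl(K_A-\tfrac12\bigr)+\tfrac12\bigl(1_\xi-1_{A\setminus\xi}\bigr).
\]
The first term has norm at most $\frac12-\varepsilon$, and the second is half of a unitary. Therefore the Hermitian operator
\[
M=1_AK1_A-1_{A\setminus\xi}+1_{W\setminus A}
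\]
is invertible on $\ell^2(W)$, with $\|M^{-1}\|\le1/\varepsilon$. Define
\begin{equation}\label{schur}
K^{A,\xi}=\bigl(K-K1_AM^{-1}1_AK\bigr)_{W\setminus A}.
\end{equation}

Formula \eqref{schur} and the Gibbs property of $\PP_K$ for $K\in\KK_\varepsilon$ are essentially known, see Shirai and Takahashi \cite{ST1,ST2}; conditional kernels for general $K$ are studied in \cite{BQS}. We prove the precise statement that we need.

\begin{lem}\label{lem-cond}
Let $S\subset W$ be finite, $K\in\KK_\varepsilon$ and $\xi\subset A\subset W\setminus S$.
\begin{itemize}
\item[1)] The matrix $(K^{A,\xi})_S$ is a continuous function of $(K,A,\xi)$, for the strong operator topology in $K$ and the product topology in $A$ and $\xi$.
\item[2)] It is a positive contraction. Its determinantal measure, denoted by $p_S(K;A,\xi)$, is a version of the conditional law of $X\cap S$ given $X\cap A=\xi$ under $\PP_K$.
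\item[3)] Let $D\ge0$ satisfy $D1_A=0$ and $K+D\in\KK_\varepsilon$. Then $X\cap A$ has the same law under $\PP_K$ and $\PP_{K+D}$, and $p_S(K;A,\xi)$ and $p_S(K+D;A,\xi)$ have a monotone coupling.
\end{itemize}
\end{lem}

\begin{proof}
1) If $(K_n,A_n,\xi_n)\to(K,A,\xi)$, then $1_{A_n}\to1_A$ and $M_n\to M$ strongly. The inverses are uniformly bounded, so
\[
M_n^{-1}-M^{-1}=M_n^{-1}(M-M_n)M^{-1}\to0
\]
strongly. Hence the entries of \eqref{schur} converge.

2) Suppose first that $A$ is finite, and let $B\subset S$. Use \eqref{homog} with $(a,b)=(0,1)$ on $\xi\cup B$ and $(a,b)=(1,-1)$ on $A\setminus\xi$. This gives
\[
\PP_K(X\cap A=\xi,\ B\subset X)=(-1)^{|A\setminus\xi|}\det\bigl(K-1_{A\setminus\xi}\bigr)_{A\cup B}.
\]
For $B=\emptyset$ the right side is nonzero, since $M$ is invertible. Dividing, we obtain from Schur's formula
\begin{equation}\label{cond-minor}
\PP_K(B\subset X\mid X\cap A=\xi)=\det(K^{A,\xi})_B.
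\end{equation}
Let $Q=(K^{A,\xi})_S$. By \eqref{cond-minor} and inclusion--exclusion, all principal minors of the Hermitian matrices $Q$ and $1-Q$ are probabilities. Thus $0\le Q\le1$.

For general $A$, take finite sets $A_n\uparrow A$. By 1), $(K^{A_n,\xi\cap A_n})_S\to(K^{A,\xi})_S$ for every $\xi$. So the limit is a positive contraction, and martingale convergence gives \eqref{cond-minor} almost surely.

3) We have $D1_A=1_AD=0$. So replacing $K$ by $K+D$ changes none of $K_A$, $M$, $K1_A$ and $1_AK$. The laws of $X\cap A$ therefore agree, and
\[
((K+D)^{A,\xi})_S=(K^{A,\xi})_S+D_S\ge(K^{A,\xi})_S .
\]
Now apply 2) and Theorem \ref{thm-finite}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-main}}\label{sec-colour}

Let $S_y$ be the support of the vector $Re_y$. Then $|S_y|\le d$, and $x\in S_y$ if and only if $y\in S_x$. For $T\subset W$ set
\[
K[T]=K+R1_TR.
\]
These operators lie between $K$ and $K+R^2$, so they belong to $\KK_\varepsilon$. The map $T\mapsto K[T]$ is continuous from $\Conf(W)$ to the strong operator topology.

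Let $(c(y))_{y\in W}$ be independent colours, uniform in $\{1,\dots,m\}$. Put
\[
L_j=K[\{c\le j\}],\qquad 0\le j\le m.
\]
Note that $L_0=K$ and $L_m=K+R^2$ do not depend on $c$.

\subsubsection{One colour}

Fix $c$ and $j\ge1$. Let
\[
A=W\setminus\bigcup_{y:\,c(y)=j}S_y,\qquad D=L_j-L_{j-1}=R1_{\{c=j\}}R.
\]
Then $D\ge0$ and $D1_A=0$. Let $\BB$ be the family of those nonempty sets $S_y$, $c(y)=j$, that are disjoint from $S_{y'}$ for every other $y'$ of colour $j$. For $B\in\BB$ and $L\in\{L_{j-1},L_j\}$, define
\[
\delta_B(L)=\sup\bigl\|p_B(L;C,X\cap C)-p_B(L;A,X\cap A)\bigr\|_{\TV},
\]
where the supremum is over all $X\subset W$ and all $C$ with $A\subset C\subset W\setminus B$. We construct three laws.

\begin{itemize}
\item Proposition \ref{prop-order}, applied to $\PP_{L_{j-1}}$, gives a pair $(X,(Z_B)_{B\in\BB})$ with $X\sim\PP_{L_{j-1}}$. Given $\xi=X\cap A$, the $Z_B$ are independent with laws $p_B(L_{j-1};A,\xi)$. Moreover, $Z_B\ne X\cap B$ with probability at most $\delta_B(L_{j-1})$.
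\item In the same way, $\PP_{L_j}$ gives a pair $(X',(Z'_B)_{B\in\BB})$.
\item By Lemma \ref{lem-cond}, 3), the sets $X\cap A$ and $X'\cap A$ have the same law. Sample $\xi$ from it. Given $\xi$, sample the pairs $(Z_B,Z'_B)$ independently, from the distinguished monotone couplings of $p_B(L_{j-1};A,\xi)$ and $p_B(L_j;A,\xi)$.
\end{itemize}

Glue the first law to the third along $(\xi,(Z_B))$, and the third to the second along $(\xi,(Z'_B))$. We obtain a coupling $\kappa_j^c$ of $\PP_{L_{j-1}}$ and $\PP_{L_j}$ under which
\begin{equation}\label{one-step}
X\cap A=X'\cap A,\qquad
\kappa_j^c(X\cap B\not\subset X')\le\delta_B(L_{j-1})+\delta_B(L_j)\quad(B\in\BB).
\end{equation}

\subsubsection{All colours}

For fixed $c$, glue $\kappa_1^c,\dots,\kappa_m^c$ into a chain $(X_0,\dots,X_m)$. Let $\pi_m(K,R)$ be the law of $(X_0,X_m)$, averaged over $c$. It is a coupling of $\PP_K$ and $\PP_{K+R^2}$.

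All the operations used are Borel in $(K,R,c)$. Let us replace $(K,R,c)$ by $(uKu^*,uRu^*,c\circ\gamma^{-1})$, where $u$ is a monomial unitary over $\gamma$. The kernels $L_j$ and their conditional kernels \eqref{schur} are conjugated by $u$. So the sets $A$, the families $\BB$ and the laws $p_B$ are transported by $\gamma$. The distinguished coupling, the construction of Proposition \ref{prop-order} and gluing all commute with bijections. Since $c\circ\gamma^{-1}$ has the same law as $c$, the map $\pi_m$ is covariant.

\subsubsection{The error at a site}

Fix $x\in W$ and $\eta>0$, and let $y\in S_x$. By Lemma \ref{lem-cond}, 1), the map
\[
(T,C,\xi)\mapsto p_{S_y}(K[T];C,\xi)
\]
is continuous on the compact space $\{T\subset W,\ \xi\subset C\subset W\setminus S_y\}$. It is therefore uniformly continuous. So there is a finite set $F_y\supset S_y$ such that, for every $T$, changing $C$ and $\xi$ outside $F_y$ changes the value by at most $\eta$ in total variation. The set $F_y$ does not depend on $m$.

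Call $y$ \emph{isolated} if there is no $y'\ne y$ with $c(y')=c(y)$ and $S_{y'}\cap F_y\ne\emptyset$. At most $d|F_y|$ sites $y'$ satisfy the last condition. Hence
\begin{equation}\label{isolated}
\Prob(y\text{ is not isolated})\le d|F_y|/m.
\end{equation}

Suppose that $y$ is isolated, and let $j=c(y)$. At step $j$ we have $S_y\in\BB$ and $F_y\setminus S_y\subset A$. Every set $C$ with $A\subset C\subset W\setminus S_y$ then agrees with $A$ on $F_y$. So $\delta_{S_y}(L_{j-1})$ and $\delta_{S_y}(L_j)$ are at most $\eta$. By \eqref{one-step},
\begin{equation}\label{good}
\Prob\bigl(x\in X_{c(y)-1}\setminus X_{c(y)}\bigm|c\bigr)\le2\eta\qquad\text{if $y$ is isolated.}
\end{equation}

If $x\in X_0\setminus X_m$, then $x\in X_{j-1}\setminus X_j$ for some $j$. By the first relation in \eqref{one-step}, this forces $j=c(y)$ for some $y\in S_x$. Combining \eqref{isolated} and \eqref{good}, we get
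\[
\pi_m(K,R)(x\in X\setminus X')\le\sum_{y\in S_x}\Bigl(2\eta+\frac{d|F_y|}{m}\Bigr).
\]
The upper limit as $m\to\infty$ is at most $2d\eta$. Since $\eta$ is arbitrary, Proposition \ref{prop-main} is proved. \qed

\subsection{Proof of Lemma \ref{lem-approx}}\label{sec-approx}

Let $T_n$ be obtained from $T$ by replacing all entries of modulus less than $1/n$ by zero. The columns of $T$ have norm at most $1$. So $T_n$ is Hermitian of degree at most $n^2$, and $\|T_n\|\le n^2$ by the Schur test.

For finitely supported $v$ we have $T_nv\to Tv$, and therefore
\[
(T_n\pm i)^{-1}(T\pm i)v-v=(T_n\pm i)^{-1}(T-T_n)v\to0.
\]
The vectors $(T\pm i)v$ are dense, so $T_n\to T$ in the strong resolvent sense. Consequently $f(T_n)\to f(T)$ strongly for every bounded continuous $f$, see \cite[Theorem VIII.20]{RS}.

Take $f(t)=\max(-r,\min(t,r))$, so that $f(T)=T$. Fix real polynomials $q_n$ with $|q_n|\le r$ and $|q_n-f|\le1/n$ on $[-n^2,n^2]$. Set $R_n(T)=q_n(T_n)$. This operator is Hermitian, has norm at most $r$ and converges strongly to $T$. Its degree is at most $d_n=\sum_{k\le\deg q_n}n^{2k}$. The map $T\mapsto T_n$ is Borel and commutes with conjugation by monomial unitaries, so the same is true of $R_n$. \qed

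\subsection{End of the proof of Theorem \ref{thm-C}}\label{sec-end}

\emph{Approximating the pair.} Let $(K,K')\in\OO$ and $0<\varepsilon<1/2$. Set
\[
K_\varepsilon=\varepsilon+(1-2\varepsilon)K,\qquad K'_\varepsilon=\varepsilon+(1-2\varepsilon)K',\qquad D=K'_\varepsilon-K_\varepsilon .
\]
Then $0\le D\le1-2\varepsilon$. Using Lemma \ref{lem-approx} with $r=(1-2\varepsilon)^{1/2}$, put
\[
R_{\varepsilon,n}=R_n(D^{1/2}),\qquad N=1-D,\qquad N_n=1-R_{\varepsilon,n}^2.
\]
Both $N$ and $N_n$ lie between $2\varepsilon$ and $1$. We have $K_\varepsilon\ge\varepsilon N$ and $N-K_\varepsilon=1-K'_\varepsilon\ge\varepsilon N$. So the operator $H=N^{-1/2}K_\varepsilon N^{-1/2}$ belongs to $\KK_\varepsilon$. Define
\[
K_{\varepsilon,n}=N_n^{1/2}HN_n^{1/2}.
\]
Then
\[
K_{\varepsilon,n}\ge\varepsilon N_n\ge2\varepsilon^2,\qquad
K_{\varepsilon,n}+R_{\varepsilon,n}^2\le1-\varepsilon N_n\le1-2\varepsilon^2.
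\]
As $n\to\infty$, we have $K_{\varepsilon,n}\to K_\varepsilon$ and $K_{\varepsilon,n}+R_{\varepsilon,n}^2\to K'_\varepsilon$ strongly. Proposition \ref{prop-main}, with parameters $2\varepsilon^2$ and $d_n$, now gives Borel covariant maps on all of $\OO$:
\[
\pi_{\varepsilon,n,m}(K,K')=\pi_m(K_{\varepsilon,n},R_{\varepsilon,n}).
\]

\emph{Choosing a sequence.} Fix a bounded metric $\rho$ for weak convergence of probability measures on $\Conf(W)$, and positive summable weights $(w_x)_{x\in W}$. For a law $\pi$ of $(X,X')$ with marginals $\pi^1,\pi^2$, set
\[
\Delta(\pi;K,K')=\rho(\pi^1,\PP_K)+\rho(\pi^2,\PP_{K'})+\sum_xw_x\,\pi(x\in X\setminus X').
\]
This function is bounded, and it is continuous in $\pi$. It vanishes exactly on the monotone couplings of $\PP_K$ and $\PP_{K'}$. For every $(K,K')\in\OO$ we have shown that
\[
\lim_{\varepsilon\to0}\ \lim_{n\to\infty}\ \lim_{m\to\infty}\Delta\bigl(\pi_{\varepsilon,n,m}(K,K');K,K'\bigr)=0.
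\]
By dominated convergence, we can choose among these maps a sequence $\sigma_l$ with $\int\Delta(\sigma_l)\,d\lambda\le2^{-l}$. Then $\Delta(\sigma_l)\to0$ almost everywhere for $\lambda$.

\emph{Making it converge.} Enumerate the cylinder events $U_1,U_2,\dots$ of $\Conf(W)^2$. The functions $(2^{-k}\sigma_l(U_k))_{k\ge1}$ form a bounded sequence in the Hilbert space $L^2(\lambda;\ell^2)$. By weak compactness and Mazur's lemma, there are finite convex combinations $\tau_l$ of $\sigma_l,\sigma_{l+1},\dots$ that converge in norm. After passing to a subsequence, the measures $\tau_l(K,K')$ converge weakly for $\lambda$-almost every $(K,K')$.

The coefficients of these combinations are constants, so the $\tau_l$ are Borel and covariant. At almost every point, the marginals of $\sigma_l$ converge to $\PP_K$ and $\PP_{K'}$, and $\sigma_l(x\in X\setminus X')\to0$ for all $x$. The same then holds for $\tau_l$.

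Let $\Omega$ be the set of $(K,K')\in\OO$ for which $\tau_l(K,K')$ converges to a monotone coupling of $\PP_K$ and $\PP_{K'}$, and let $\pi(K,K')$ be the limit. The set $\Omega$ is Borel and $\lambda(\Omega)=1$. Since the $\tau_l$ are covariant, $\Omega$ is invariant under monomial unitaries and $\pi$ is covariant. Theorem \ref{thm-C} is proved. \qed

\section{Appendix: coupling along a random order}

The statement below holds for any law on $\Conf(W)$. It combines two classical devices. One is the step-by-step maximal coupling with a product measure, as in Marton's work \cite{Marton}. The other is the use of a random order to define an invariant ``past'', which goes back to Kieffer \cite{Kieffer}.

Let $\PP$ be a probability measure on $\Conf(W)$, let $A\subset W$, and let $\BB$ be a family of disjoint nonempty finite subsets of $W\setminus A$. For $B\in\BB$ and $A\subset C\subset W\setminus B$, let $p_B(C,\xi)$ be a version of the conditional law of $X\cap B$ given $X\cap C=\xi$. We assume that it is Borel in $(C,\xi)$.

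\begin{prop}\label{prop-order}
Suppose that $\|p_B(C,X\cap C)-p_B(A,X\cap A)\|_{\TV}\le\delta_B$ for all such $B$ and $C$ and all $X\subset W$. Then there is a random pair $(X,(Z_B)_{B\in\BB})$, with $X\sim\PP$ and $Z_B\subset B$, such that:
\begin{itemize}
\item[1)] given $X\cap A$, the $Z_B$ are independent with laws $p_B(A,X\cap A)$;
\item[2)] $\Prob(Z_B\ne X\cap B)\le\delta_B$ for every $B\in\BB$.
\end{itemize}
Its law depends in a Borel way on the data $(\PP,A,\BB,(p_B))$ and commutes with bijections of $W$.
\end{prop}

\begin{proof}
For two laws $p,q$ on a finite set, consider the following random move from a point $a$. Stay at $a$ with probability $\min(1,q(a)/p(a))$, read as $1$ if $p(a)=0$. Otherwise, jump to a point drawn from the law proportional to $(q-p)_+$. If $a\sim p$, then the outcome has law $q$, and it differs from $a$ with probability $\|p-q\|_{\TV}$.

Sample $X\sim\PP$ and, independently, i.i.d.\ labels $(s_B)_{B\in\BB}$ uniform in $[0,1]$. Define the past of $B$ by
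\[
C_B=A\cup\bigcup_{B':\,s_{B'}<s_B}B'.
\]
Given $X$ and the labels, obtain $Z_B$ from $X\cap B$ by the move above, with
\[
p=p_B(C_B,X\cap C_B),\qquad q=p_B(A,X\cap A).
\]
Use independent randomness for different $B$. The construction involves no choices, which gives the last assertion.

Now fix the labels, which are almost surely distinct. Let $B_1,\dots,B_r$ be finitely many blocks, listed by increasing label. For $i<r$ we have $C_{B_i}\cup B_i\subset C_{B_r}$. So $Z_{B_1},\dots,Z_{B_{r-1}}$ are functions of $X\cap C_{B_r}$ and of randomness independent of $X$. Given these variables and $X\cap C_{B_r}$, the set $X\cap B_r$ therefore still has law $p_{B_r}(C_{B_r},X\cap C_{B_r})$.

It follows that, under the same conditioning, $Z_{B_r}$ has law $p_{B_r}(A,X\cap A)$ and differs from $X\cap B_r$ with probability at most $\delta_{B_r}$. This proves 2). By induction on $r$, the joint law of $Z_{B_1},\dots,Z_{B_r}$ given $X\cap A$ is the product of the laws $p_{B_i}(A,X\cap A)$. This product does not depend on the labels, and 1) follows.
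\end{proof}

\end{document}
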